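\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{url,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newenvironment{proofof}[1]{\smallskip\noindent{\bf Proof of #1.}}%
        {\hspace*{\fill}$\Box$\par\smallskip}

\newcommand{\eps}{\epsilon}
\newcommand{\cov}{\mathrm{OPT}_{\mathrm{cov}}}
\newcommand{\flow}{\mathrm{OPT}_{\mathrm{flow}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title{Weighted Flow Time on Identical Machines Has No Constant Approximation, Even with Migration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

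\begin{abstract}
This paper studies preemptive scheduling with migration when jobs arrive over time on identical machines. On one machine, total weighted flow time has a polynomial time approximation scheme. On many machines, every sum of non-decreasing job costs has an $O(1)$-approximation, provided that all jobs arrive together. It has been open whether a constant ratio is possible when there are both many machines and release dates.

This paper shows that it is not. Weighted flow time is NP-hard to approximate within \emph{any} constant, and it has no $o(\log\log n)$-approximation unless NP has quasi-polynomial time algorithms. Both statements hold when all numbers in the input are at most $n^2$. For general cost functions, an $\Omega(\log n)$ factor is NP-hard. The same is true without release dates on related machines and under restricted assignment. This rules out a constant ratio in each of the three extensions of the general scheduling problem proposed by Moseley (ICALP 2019).

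The proof makes the cuts of the standard scheduling flow network behave like the elements of a covering problem, called \emph{ranked cover}. A multilayered PCP is then shown to have exactly the geometry that this covering problem requires.
\end{abstract}

\section{Introduction}

A basic task in a server system is to share $m$ identical machines among $n$ jobs that arrive over time. The most common measure of service is a job's \emph{flow time}, the time from its arrival to its completion. When jobs have different priorities, the scheduler would like to minimize the weighted sum of the flow times. This paper asks how well this can be done in polynomial time when the scheduler knows the whole input and may move jobs freely between machines.

\medskip
\noindent\textbf{Scheduling Model:} Job $j$ has a release date $r_j$, a processing time $p_j$ and a non-decreasing cost function $g_j$. Both \emph{preemption} and \emph{migration} are allowed, but a job never runs on two machines at once. The \emph{general scheduling problem} (GSP) asks for a schedule minimizing $\sum_j g_j(C_j)$, where $C_j$ is the completion time of $j$. The following special cases are relevant here. In each, $w_j$ is the weight of job $j$.

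\begin{itemize}
\item \textbf{Weighted Flow Time:} The cost of $j$ is $w_j(C_j-r_j)$. This is the problem $P\,|\,r_j,\mathrm{pmtn}\,|\sum w_jF_j$.
\item \textbf{Weighted Tardiness:} Job $j$ has a due date $d_j$ and costs $w_j\max\{0,C_j-d_j\}$. Taking $d_j=r_j$ gives weighted flow time.
\item \textbf{Weighted Throughput Minimization:} Job $j$ costs $w_j$ if $C_j>d_j$ and nothing otherwise.
\end{itemize}

Two lines of work have produced constant approximations. The first keeps release dates and uses one machine. A constant ratio for weighted flow time in this setting was a prominent open problem \cite{SW99}, solved by Batra, Garg and Kumar \cite{BGK18} and Feige, Kulkarni and Li \cite{FKL19}. A PTAS is now known \cite{ARW23}. The second line keeps many machines and drops release dates. Moseley \cite{Mos19} gave an $O(\log\log nP)$-approximation for the GSP in this setting, where $P$ is the ratio of the largest to the smallest processing time. Bansal and Batra \cite{BB21} improved the ratio to $O(1)$.

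The natural goal is to join the two lines. Moseley \cite{Mos19} suggested that $O(1)$-approximations might exist with release dates, and also on related machines and under restricted assignment. Bansal and Batra \cite{BB21} posed the problem of finding a good linear program for release dates. For a constant number of machines there is a quasi-polynomial time approximation scheme for weighted flow time \cite{ARW24}. The known inapproximability results on identical machines concern schedules that may not migrate or may not preempt. With migration, the feasibility of a set of deadlines is decided by a maximum flow, so those arguments have no packing problem to start from. To the best of our knowledge, even a PTAS for weighted flow time on $m$ machines with migration had not been ruled out.

\medskip
\noindent\textbf{Results:} The main theorem shows that no constant ratio is achievable.

\begin{theorem}\label{thm:main}
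Consider minimizing weighted flow time on identical machines with preemption and migration, where $m$ is part of the input.
\begin{enumerate}
\item For every constant $\alpha\ge1$, it is NP-hard to approximate the optimum within a factor $\alpha$. This holds on instances with $O(\alpha)$ distinct weights.
\item There is a constant $c>0$ such that no polynomial or quasi-polynomial time algorithm has ratio $c\log\log n$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.
\end{enumerate}
Both statements hold when all release dates, processing times and weights are integers at most $n^2$.
\end{theorem}

The theorem applies to weighted tardiness and to the GSP, and it also rules out pseudo-polynomial time algorithms. It is proved by a gap reduction. Hence no relaxation that can be solved in polynomial time has a constant integrality gap, unless $\mathrm{P}=\mathrm{NP}$.

When costs are step functions and numbers are written in binary, the same construction gives a larger bound. The proof is in Appendix~\ref{sec:throughput}.

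\begin{theorem}\label{thm:throughput}
There is a constant $c>0$ such that it is NP-hard to approximate weighted throughput minimization within $c\log n$ on identical machines with release dates, preemption and migration.
\end{theorem}

Different machine speeds can take over the role of release dates. The next theorem shows that the result of Bansal and Batra does not extend to the two other environments proposed in \cite{Mos19}. Its proof is in Appendix~\ref{sec:related}. The restricted assignment case is elementary and is included for completeness.

\begin{theorem}\label{thm:related}
There is a constant $c>0$ such that it is NP-hard to approximate the GSP with preemption and migration within $c\log n$ on related machines, even if all jobs are released at time $0$. The same holds under restricted assignment.
\end{theorem}

\medskip
\noindent\textbf{Overview of Technical Contributions:} Deadlines are feasible exactly when every set of jobs $A$ fits into the machine time that $A$ can use. This gives one covering constraint for each $A$, and postponing a job helps some of these constraints. With a common release date, the constraints that matter can be arranged on a line, and the help from a postponement is a trapezoid over that line \cite{BB21}. This simple shape is what makes a constant ratio possible.

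The first observation is that with release dates the help can be an \emph{arbitrary monotone function}. Suppose the number of available machines may vary over time. A time slot with $c$ machines is a bottleneck for $A$ only if $A$ has about $c$ or more jobs alive there. Along a chain of sets $A_1\subset A_2\subset\cdots$, each slot therefore contributes one step, and a job that spans many slots contributes a staircase. Now give the constraints rapidly increasing demands. At the scale of one constraint all earlier steps are negligible, so the staircase can help an arbitrary \emph{subset} of the constraints. This encodes set cover, at the price of one numerical scale per element.

That price is too high for flow time. There, an unavailable machine is simulated by a stream of tiny jobs, and the length of the stream grows with the numbers involved. The main step is to let many elements share a scale. The elements are placed in a grid whose columns are periods of time and whose rows are the levels of the chain. Each set lives in one column, and its staircase may pass through rows of larger scale without affecting them. Section~\ref{sec:ranked} formalizes this as the ranked cover problem.

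Ranked cover is shown to be hard using the multilayered PCP of Dinur, Guruswami, Khot and Regev \cite{DGKR05}. A vertex in layer $\ell$ of that PCP consists of $\ell$ clauses and $k-\ell$ variables. The clauses are used to index the row and the variables to index the time interval. With $k$ layers this gives a gap of $\Omega(k)$ using only $2^{O(k)}$ scales, \emph{independent of the size of the formula}. The time intervals are nested to depth $k$. This allows the deadlines to be enforced by flow time costs alone.

Several ingredients are standard. The partition gadget is a variant of those of Lund and Yannakakis \cite{LY94} and Feige \cite{Feige98}. Layers at separated scales lead to $\Omega(\log\log n)$ hardness for other problems in \cite{CN06,CGNS08}. The layout of the layers resembles the families of rectangles used by Pach and Tardos \cite{PT13} for $\eps$-net lower bounds. Streams of short jobs are a common device in flow time lower bounds \cite{LR07,BLMP06}. The new parts are the ranked cover problem, its realization by the cuts of a scheduling instance, and the embedding of the PCP into it.

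\medskip
\noindent\textbf{Other Related Work}

\medskip
\noindent\textbf{Single Machine}. Weighted flow time is strongly NP-hard \cite{LLLR84}. For the GSP with release dates, Bansal and Pruhs \cite{BP14} gave an $O(\log\log P)$-approximation. Armbruster, Rohwedder and Wiese \cite{ARW25} gave a $(2+\eps)$-approximation in quasi-polynomial time for quasi-polynomially bounded processing times. Online, no algorithm for weighted flow time is $O(1)$-competitive, even with randomization \cite{Lin26}.

\medskip
\noindent\textbf{Identical Machines}. For unit weights, SRPT is an $O(\log\min\{P,n/m\})$-approximation \cite{LR07} and the problem is strongly NP-hard \cite{BCDP15}. In the model without migration, total flow time is hard to approximate within $\Omega(\log^{1-\eps}P)$ \cite{GK07,GKM08}, and the weighted version is hard within a polynomial factor (see \cite{BK15}). Online algorithms for weighted flow time have polynomial lower bounds \cite{CKZ01}. Constant ratios become possible if the algorithm's machines are faster by a factor $1+\eps$ \cite{CGKM09}.

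\section{Preliminaries}\label{sec:prelim}

Write $[t]=\{1,\dots,t\}$, and $p(A)=\sum_{j\in A}p_j$ for a set of jobs $A$. Logarithms are to base $2$. On identical machines, the lower bounds on cost proved below allow preemptions at arbitrary real times, and the schedules constructed preempt only at integer times once the instance is scaled to integers. So the results hold in both the continuous and the slotted model.

A \emph{game} $G$ is a bipartite graph $(U,V,E)$ together with a surjective map $\pi_e:[7]\to[2]$ for each edge $e$. Vertices of $U$ have degree $3$ and vertices of $V$ have degree $5$. For $t\ge1$, a strategy for the repeated game $G^t$ is a pair of functions $f:U^t\to[7]^t$ and $f':V^t\to[2]^t$. It wins on a tuple of edges $(e_1,\dots,e_t)$, where $e_i=(u_i,v_i)$, if
\[
\pi_{e_i}\big(f(u_1,\dots,u_t)_i\big)=f'(v_1,\dots,v_t)_i\qquad\text{for all }i\in[t].
\]
Let $\val(G^t)$ be the largest fraction of $E^t$ on which a strategy wins. The next statement combines the PCP theorem, Feige's clause--variable game for 3SAT-5 and Raz's parallel repetition theorem.

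\begin{theorem}[\cite{AS98,ALMSS98,Feige98,Raz98}]\label{thm:pcp}
There is a constant $\theta\in(0,1)$ and a polynomial time reduction from SAT to games with the following property. A satisfiable formula gives a \emph{yes game}, with $\val(G^1)=1$. An unsatisfiable formula gives a \emph{no game}, with $\val(G^t)\le\theta^t$ for all $t\ge1$.
\end{theorem}

The following is used only for Theorems~\ref{thm:throughput} and~\ref{thm:related}.

\begin{theorem}[\cite{RS97,DS14}]\label{thm:setcover}
There is a constant $c>0$ such that it is NP-hard to approximate minimum set cover with $H$ elements and $K$ sets within a factor $c\log(H+K)$.
\end{theorem}

\section{Scheduling with Deadlines and Varying Capacity}\label{sec:deadline}

It is convenient to work first in a model with hard deadlines, where the number of machines changes over time. Time is divided into \emph{slots}. Slot $\tau$ has an integer length $L_\tau$ and a \emph{capacity} $c_\tau$, the number of machines available during it. Each job has an integer processing time and a \emph{window}, which is a set of consecutive slots. Let $J_\tau$ be the set of jobs whose window contains $\tau$. The \emph{slack} of a set of jobs $A$ is
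\[
\Phi(A)=\sum_\tau L_\tau\min\{c_\tau,|A\cap J_\tau|\}-p(A).
\]
The next theorem is the cut condition for Horn's flow network \cite{Horn74}, the network that also underlies \cite{Mos19}. A short proof is in Appendix~\ref{sec:omitted}.

\begin{theorem}\label{thm:flow}
All jobs can be processed within their windows if and only if $\Phi(A)\ge0$ for every set of jobs $A$. In this case there is such a schedule that preempts only at integer times.
\end{theorem}

The slack is easiest to compute by comparison with a \emph{reference schedule} that leaves no available machine idle. Suppose that for each slot a set $F_\tau\subseteq J_\tau$ of exactly $c_\tau$ jobs is fixed. Let $\bar p_j=\sum_{\tau:\,j\in F_\tau}L_\tau$ be the processing that $j$ receives if $F_\tau$ is run throughout each slot $\tau$. Define
\[
\gamma_\tau(A)=\min\big\{|F_\tau\setminus A|,\ |(A\cap J_\tau)\setminus F_\tau|\big\},
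\qquad
\Delta(A)=\sum_{j\in A}(p_j-\bar p_j).
\]
Since $\gamma_\tau(A)=\min\{c_\tau,|A\cap J_\tau|\}-|A\cap F_\tau|$, it follows that
\begin{equation}\label{eq:slack}
\Phi(A)=\sum_\tau L_\tau\gamma_\tau(A)-\Delta(A).
\end{equation}
Here $\Delta(A)$ is the extra processing that $A$ needs, and $\gamma_\tau(A)\ge0$ is the number of machines that $A$ can take from other jobs in slot $\tau$. Note that $\gamma_\tau(A)=0$ exactly when one of the sets $F_\tau$ and $A\cap J_\tau$ contains the other.

\section{A Covering Problem with Ranked Rows}\label{sec:ranked}

This section defines the covering problem that the cuts will simulate and proves that it is hard.

\begin{definition}\label{def:ranked}
A \emph{ranked cover} instance has rows $[H]$ and columns $[K]$. Row $h$ has a \emph{rank} $\rho_h\in\{0,\dots,R-1\}$ and a partition $\cP_h$ of $[K]$ into intervals. Column $x$ has a \emph{last row} $s_x\in[H]$ and a non-empty set of rows $S_x\subseteq[s_x]$. These must satisfy the \emph{rank condition}
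\begin{equation}\label{eq:rank}
h'\in S_x\ \text{ and }\ h'<h\le s_x\quad\Longrightarrow\quad\rho_{h'}<\rho_h .
\end{equation}
An \emph{element} is a pair $(h,I)$ with $I\in\cP_h$. Column $x$ \emph{covers} $(h,I)$ if $x\in I$ and $h\in S_x$. A \emph{cover} is a set of columns that covers every element. It is required that $[K]$ is a cover, and $\cov$ denotes the smallest size of a cover.

The instance has \emph{depth} $k$ if there are partitions $\cQ_1,\dots,\cQ_k$ of $[K]$ into intervals, each refining the next, such that every $\cP_h$ is one of them.
\end{definition}

Every set cover instance with elements $[H]$ and non-empty sets $S_1,\dots,S_K$ is a ranked cover instance: take $\cP_h=\{[K]\}$, $\rho_h=h-1$ and $s_x=H$. This uses $R=H$ ranks. The flow time instance built later has size exponential in $R$ and in the depth. So the goal is to prove hardness when both are small.

\begin{lemma}\label{lem:hard}
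Given a game $G$ and an integer $k\ge1$, one can construct in time $|E|^{2^{O(k)}}$ a ranked cover instance of depth $k$ with $R=k\cdot140^k$ and $H,K\le|E|^{O(k)}$ such that
\begin{enumerate}
\item if $G$ is a yes game, then $\cov\le|E|^k$;
\item if $G$ is a no game, then $\cov\ge\frac{1-\theta}{32}\,k\,|E|^k$.
\end{enumerate}
\end{lemma}

The construction uses the following gadget. Call a set $Y\subseteq\Sigma\times[D]$ \emph{sparse} if $|Y|\le kD$ and every $\sigma\in\Sigma$ occurs in at most $D/2$ pairs of $Y$. The proof is a union bound and is given in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:gadget}
Let $|\Sigma|\le7^k$, $D\le5^k$ and $q=140^k$. In time $2^{2^{O(k)}}$ one can find functions $\varphi_1,\dots,\varphi_q:\Sigma\to[D]$ with the following property. For every sparse set $Y$ there is an $i\in[q]$ such that $(\sigma,\varphi_i(\sigma))\notin Y$ for all $\sigma\in\Sigma$.
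\end{lemma}

\medskip
\noindent\textbf{The Layers:} Throughout, $\be=(e_1,\dots,e_k)\in E^k$ is a tuple of edges with $e_i=(u_i,v_i)$, and $\ba=(a_1,\dots,a_k)\in[7]^k$ is a tuple of labels. For each layer $\ell\in[k]$ define
\begin{align*}
z_\ell(\be)&=(u_1,\dots,u_\ell,v_{\ell+1},\dots,v_k)&&\in Z_\ell:=U^\ell\times V^{k-\ell},\\
\lambda_\ell(\be,\ba)&=\big(a_1,\dots,a_\ell,\pi_{e_{\ell+1}}(a_{\ell+1}),\dots,\pi_{e_k}(a_k)\big)&&\in\Sigma_\ell:=[7]^\ell\times[2]^{k-\ell}.
\end{align*}
Call $z_\ell(\be)$ the \emph{view} of $\be$ in layer $\ell$. Every $z\in Z_\ell$ is the view of exactly $D_\ell=3^\ell5^{k-\ell}$ tuples. Number these tuples $1,\dots,D_\ell$ in any way, and let $\nu_\ell(\be)$ be the number given to $\be$. Let $\varphi_{\ell,1},\dots,\varphi_{\ell,q}$ be the functions of Lemma~\ref{lem:gadget} for $\Sigma_\ell$ and $D_\ell$.

Consider the set cover instance with an element $(z,i)$ for every $\ell\in[k]$, $z\in Z_\ell$ and $i\in[q]$, and a set for every pair $(\be,\ba)$. The set $(\be,\ba)$ covers $(z,i)$, where $z\in Z_\ell$, if
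\begin{equation}\label{eq:covers}
z_\ell(\be)=z\qquad\text{and}\qquad\varphi_{\ell,i}\big(\lambda_\ell(\be,\ba)\big)=\nu_\ell(\be).
\end{equation}
Every element is covered by some set. Indeed, take any $\sigma\in\Sigma_\ell$ and the tuple $\be$ with view $z$ and number $\varphi_{\ell,i}(\sigma)$. Since the maps $\pi_e$ are surjective, there is an $\ba$ with $\lambda_\ell(\be,\ba)=\sigma$. Sets that cover nothing are discarded.

\medskip
\noindent\textbf{The Rows and Columns:} This set system is now arranged as a ranked cover instance.

The columns are the sets $(\be,\ba)$, sorted lexicographically by $(v_k,v_{k-1},\dots,v_1)$ with ties broken arbitrarily. Let $\cQ_\ell$ group together the columns that agree on $(v_{\ell+1},\dots,v_k)$. Each group is an interval, and $\cQ_\ell$ refines $\cQ_{\ell+1}$.

The rows are the pairs $(\omega,i)$, where $\omega\in U^\ell$ is a word of some length $\ell\in[k]$ and $i\in[q]$. They are sorted by $\omega$ in dictionary order, so that a word precedes its extensions, and then by $i$. Row $(\omega,i)$ has rank $(\ell-1)q+i-1$ and partition $\cQ_\ell$. The element $(z,i)$ with $z=(u_1,\dots,u_\ell,v_{\ell+1},\dots,v_k)$ is identified with the row $((u_1,\dots,u_\ell),i)$ together with the interval of $\cQ_\ell$ given by $(v_{\ell+1},\dots,v_k)$.

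For a column $x=(\be,\ba)$, let $s_x$ be the row $((u_1,\dots,u_k),q)$, and let
\[
S_x=\big\{((u_1,\dots,u_\ell),i)\ :\ \ell\in[k],\ i\in[q],\ \varphi_{\ell,i}(\lambda_\ell(\be,\ba))=\nu_\ell(\be)\big\}.
\]
With these definitions, covering in the sense of Definition~\ref{def:ranked} is the same as~\eqref{eq:covers}.

\medskip
\begin{proofof}{Lemma~\ref{lem:hard}}
The instance has depth $k$ and $R=kq$ ranks, with $H\le kq|E|^k$ and $K\le(7|E|)^k$. The running time follows from Lemma~\ref{lem:gadget}.

To check the rank condition, let $h'=(\omega',i')\in S_x$ and let $h=(\omega,i)$ satisfy $h'<h\le s_x$. The word $\omega'$ is a prefix of $(u_1,\dots,u_k)$, and $\omega$ lies between these two words in dictionary order. Hence $\omega'$ is a prefix of $\omega$. Either $\omega$ is longer than $\omega'$, or $\omega=\omega'$ and $i>i'$. In both cases $\rho_h>\rho_{h'}$.

\emph{Yes games.} Let $f:U\to[7]$ and $f':V\to[2]$ win on every edge. For each $\be$, choose the column $(\be,\ba)$ with $\ba=(f(u_1),\dots,f(u_k))$, unless it was discarded. For such a pair,
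\[
\lambda_\ell(\be,\ba)=\big(f(u_1),\dots,f(u_\ell),f'(v_{\ell+1}),\dots,f'(v_k)\big).
\]
This depends only on the view $z=z_\ell(\be)$, so call it $\sigma(z)$. The element $(z,i)$ is covered by the column chosen for the tuple with view $z$ and number $\varphi_{\ell,i}(\sigma(z))$. Thus $\cov\le|E|^k$.

\emph{No games.} Let $X$ be a cover. We may assume $|X|\le k|E|^k/2$, since otherwise the bound holds. For $z\in Z_\ell$, let $X_z$ be the set of columns $(\be,\ba)\in X$ with $z_\ell(\be)=z$. Call $z$ \emph{light} if $|X_z|\le kD_\ell$. In each layer the sets $X_z$ partition $X$, and $|Z_\ell|=|E|^k/D_\ell$. So at least half of $Z_\ell$ is light.

Fix a light $z\in Z_\ell$ and let $Y_z=\{(\lambda_\ell(\be,\ba),\nu_\ell(\be)):(\be,\ba)\in X_z\}$. All of the elements $(z,1),\dots,(z,q)$ are covered, so Lemma~\ref{lem:gadget} shows that $Y_z$ is not sparse. Since $|Y_z|\le kD_\ell$, some $\sigma(z)\in\Sigma_\ell$ occurs in more than $D_\ell/2$ pairs of $Y_z$. For views that are not light, choose $\sigma(z)\in\Sigma_\ell$ arbitrarily.

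Say that $(\be,\ell)$ is \emph{matched} if $X$ contains a column $(\be,\ba)$ with $\lambda_\ell(\be,\ba)=\sigma(z_\ell(\be))$. Charge each matched pair to one such column, and let $t_x$ be the number of pairs charged to $x\in X$. Each light view of layer $\ell$ accounts for more than $D_\ell/2$ matched pairs. Therefore
\begin{equation}\label{eq:first}
\sum_{x\in X}t_x\ \ge\ \sum_{\ell=1}^k\frac{|E|^k}{2D_\ell}\cdot\frac{D_\ell}{2}\ =\ \frac{k|E|^k}{4}.
\end{equation}

Suppose that $(\be,\ell)$ and $(\be,\ell')$ are charged to the same column, where $\ell<\ell'$. The definition of $\lambda$ gives
\begin{equation}\label{eq:consistent}
\pi_{e_i}\big(\sigma(z_{\ell'}(\be))_i\big)=\sigma(z_\ell(\be))_i\qquad\text{for all }\ell<i\le\ell'.
\end{equation}
For given $\ell<\ell'$, at most a $\theta^{\ell'-\ell}$ fraction of all tuples $\be$ satisfy~\eqref{eq:consistent}. To see this, fix the edges $e_i$ with $i\le\ell$ or $i>\ell'$. Then $z_{\ell'}(\be)$ is a function of $(u_{\ell+1},\dots,u_{\ell'})$ and $z_\ell(\be)$ is a function of $(v_{\ell+1},\dots,v_{\ell'})$. So $\sigma$ defines a strategy for $G^{\ell'-\ell}$, and~\eqref{eq:consistent} says that this strategy wins.

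The sum $\sum_x t_x^2$ counts the triples $(\be,\ell,\ell')$ for which $(\be,\ell)$ and $(\be,\ell')$ are charged to the same column, including those with $\ell=\ell'$. Hence
\begin{equation}\label{eq:second}
\sum_{x\in X}t_x^2\ \le\ |E|^k\sum_{\ell,\ell'\in[k]}\theta^{|\ell-\ell'|}\ \le\ \frac{2k|E|^k}{1-\theta}.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{eq:first} and~\eqref{eq:second} give $|X|\ge(\sum_xt_x)^2/\sum_xt_x^2\ge\frac{1-\theta}{32}k|E|^k$.
\end{proofof}

\section{The Reduction}\label{sec:reduction}

This section turns a ranked cover instance of depth $k$ into an instance of weighted flow time. The first stage builds an instance with hard deadlines in the model of Section~\ref{sec:deadline}. The second stage removes the capacities and the deadlines.

\medskip
\noindent\textbf{Informal Description and Intuition:} Each column becomes a block of time. Each element $(h,I)$ becomes two jobs that are alive during the blocks of $I$. The \emph{upper} job needs $\delta_h$ more processing than the reference schedule gives it, and the \emph{lower} job needs $\delta_h$ less. Here $\delta_h$ is exponential in the rank of $h$. So the element is a request to move $\delta_h$ units of machine time from the lower job to the upper job.

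The jobs alive in a block are arranged in a list, and the reference schedule always runs an initial segment of the list. This lets machine time move down the list freely but not up. The only way to move it up is through a job that belongs to the column. If this job is postponed, it vacates a \emph{home} slot of length $\delta_h$ for each $h\in S_x$, where the upper job of row $h$ is the next in line. It makes up the work in an \emph{escape} slot, by displacing jobs at or above row $s_x$ in the list. Time vacated for a row $h'$ can also reach a later row $h\le s_x$. By the rank condition, this amount is too small to matter.

In the second stage, streams of tiny jobs occupy the machines that should be unavailable. Each deadline is followed by a long \emph{gap} during which the streams occupy every machine. A job that misses its deadline must wait out the gap, which makes its flow time large.

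\subsection{Formal Description of the Reduction}

\noindent\textbf{The Deadline Instance:} Let
\[
m=2H,\qquad\delta_h=(K+1)^{\rho_h},\qquad M=1+\sum_{(h,I)}\delta_h,
\]
where the sum is over all elements. Time consists of blocks $1,\dots,K$, in this order.

For each element $(h,I)$ there are two \emph{row jobs}. The upper job has \emph{position} $2h-1$ and the lower job has position $2h$. The window of both jobs is the union of the blocks $x\in I$. Thus each block lies in the window of exactly one row job of each position in $[2H]$, and within a block these jobs are named by their positions. For each column $x$ there is a \emph{column job} $j_x$.

Block $x$ consists of the following slots, in the order listed. The last column of the table defines the reference schedule.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|l}
Slot & Length & Capacity & Reference set $F_\tau$\\\hline
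\emph{sorting} slot $i$, for each $i\in[2H]$ & $M$ & $i$ & positions $1,\dots,i$\\
\emph{home} slot $h$, for each $h\in S_x$ & $\delta_h$ & $2h-1$ & $j_x$ and positions $1,\dots,2h-2$\\
one \emph{escape} slot & $M$ & $2s_x$ & positions $1,\dots,2s_x$
\end{tabular}
\end{center}
The \emph{short window} of $j_x$ consists of the home slots of block $x$. Its \emph{long window} also includes the escape slot. The processing times are
\[
p_j=\begin{cases}
\bar p_j+\delta_h&\text{if $j$ is an upper job of row $h$,}\\
\bar p_j-\delta_h&\text{if $j$ is a lower job of row $h$,}\\
\bar p_j&\text{if $j$ is a column job.}
\end{cases}
\]
These are positive integers. Indeed, $S_x$ is non-empty, and every row job runs in a sorting slot of capacity $2H$, so it has $\bar p_j\ge M>\delta_h$.

For $X\subseteq[K]$, let $\Phi_X$ be the slack function when $j_x$ has its long window for $x\in X$ and its short window otherwise.

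\medskip
\noindent\textbf{The Flow Time Instance:} Let $\Gamma_0$ be the total length of the slots above, which will be called the \emph{original} slots. Let $Q=5HK^3$ and $\Gamma_i=Q^i\,\Gamma_0$ for $i\in[k+2]$.

Short windows have \emph{level} $1$ and long windows have level $2$. For each $\ell\in[k]$ and $I\in\cQ_\ell$, the union of the blocks in $I$ is a window of level $\ell+2$. For each row $h$ fix an $\ell$ with $\cP_h=\cQ_\ell$, and give the jobs of this row level $\ell+2$.

At the right end of each window of level $i$, insert a \emph{gap} of level $i$. This is a new slot of length $\Gamma_i$ and capacity $0$. Gaps inserted at the same point are placed in increasing order of level. There are at most $K$ gaps of each level. A window still extends from the start of its first original slot to the end of its last original slot.

Let $T$ be the total length and $S$ the total number of the slots, including the gaps. Let
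\[
\eps=\frac{1}{16\,S^2m^2KT}.
\]
The flow time instance has $m$ machines, which are always available, and the following jobs.
\begin{itemize}
\item Each row job is released at the start of its window. Its weight is $K/\Gamma_i$, where $i$ is its level.
\item Each column job is released at the start of its short window. Its weight is $1/\Gamma_1$.
\item For each slot $\tau=[t,t+L_\tau)$, original or gap, $m-c_\tau$ \emph{stream jobs} are released at each of the times $t,t+\eps,\dots,t+L_\tau-\eps$. Each has processing time $\eps$ and weight $1/(mT)$.
\end{itemize}
Let $\flow$ be the optimal weighted flow time of this instance.

\section{Feasibility and Cost of the Schedules}\label{sec:cost}

The analysis has three parts. The first shows that the deadline instance simulates ranked cover exactly. The second shows that the flow time instance does so up to an additive constant. The third bounds the size of the instance.

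\medskip
\noindent\textbf{Feasibility of the Deadlines:} The next lemma is the heart of the reduction. It is proved in Section~\ref{sec:feasible}.

\begin{lemma}\label{lem:feasible}
Let $X\subseteq[K]$.
\begin{enumerate}
\item If $X$ is a cover, then $\Phi_X(A)\ge0$ for every set $A$ of row and column jobs.
\item If $X$ is not a cover, then $\Phi_X(A)\le-1$ for some such set $A$. If in addition $s_x=H$ for all $x$, then $A$ can be chosen to contain no job $j_x$ with $x\in X$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Cost and Size of the Flow Time Instance:} The following lemma is proved in Section~\ref{sec:flowcost}.

\begin{lemma}\label{lem:cost}
$\cov\le\flow\le\cov+2$.
\end{lemma}

The calculation behind the next proposition is in Appendix~\ref{sec:omitted}.

\begin{proposition}\label{prop:size}
The flow time instance has $n\le(2HK)^{O(R+k)}$ jobs and can be constructed in time $(2HK)^{O(R+k)}$. It has at most $k+2$ distinct weights. After time and weights are scaled, all release dates, processing times and weights are integers at most $n^2$.
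\end{proposition}

These facts give the main theorem.

\begin{proofof}{Theorem~\ref{thm:main}}
Take a game $G$ from Theorem~\ref{thm:pcp} and an integer $k\ge1$. Apply Lemma~\ref{lem:hard} and then the reduction of Section~\ref{sec:reduction}. By Proposition~\ref{prop:size}, the running time and the number of jobs are at most $|E|^{2^{O(k)}}$. By Lemma~\ref{lem:cost},
\[
\flow\le|E|^k+2\le2|E|^k\quad\text{for a yes game},\qquad
\flow\ge\tfrac{1-\theta}{32}\,k|E|^k\quad\text{for a no game}.
\]
Scaling multiplies both bounds by the same known number. So an algorithm with ratio less than $(1-\theta)k/64$ distinguishes the two cases.

For the first statement, let $k$ be the smallest integer greater than $64\alpha/(1-\theta)$. The reduction runs in polynomial time and uses at most $k+2=O(\alpha)$ weights.

For the second, let $k=\lceil\log\log|E|\rceil$. The reduction runs in time $2^{\mathrm{polylog}|E|}$, and $\log\log n\le Ck$ for an absolute constant $C$. Take $c<(1-\theta)/(64C)$. A quasi-polynomial time algorithm with ratio $c\log\log n$ would then decide SAT in quasi-polynomial time.
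\end{proofof}

\subsection{Proof of Lemma~\ref{lem:feasible}: Covers and Cuts}\label{sec:feasible}

Both parts use~\eqref{eq:slack}. In the deadline instance, $\Delta(A)$ is the sum of the values $\delta_h$ over the upper jobs in $A$, minus the same sum over the lower jobs in $A$. In particular, $\Delta(A)<M$ for every $A$.

\medskip
\noindent\textbf{Covers Are Feasible:} Let $X$ be a cover and fix $A$.

Suppose first that in some block, position $i$ is not in $A$ but position $i+1$ is. In sorting slot $i$ of that block, position $i$ lies in $F_\tau\setminus A$ and position $i+1$ lies in $(A\cap J_\tau)\setminus F_\tau$. So $\gamma_\tau(A)\ge1$, and $\Phi_X(A)\ge M-\Delta(A)>0$.

Otherwise, in each block $x$ the row jobs of $A$ are the positions $1,\dots,n_x$ for some $n_x\ge0$. Then a lower job is in $A$ only if its upper job is. Call an element \emph{split} if its upper job is in $A$ and its lower job is not. It follows that
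\[
\Delta(A)=\sum_{(h,I)\text{ split}}\delta_h .
\]
If $(h,I)$ is split, then $n_x=2h-1$ for every $x\in I$. So two split elements whose intervals share a column lie in the same row, and are therefore equal. That is, distinct split elements have disjoint intervals.

For each split element $(h,I)$, choose a column $x\in X$ that covers it. The chosen columns are distinct. It suffices to find in block $x$ a slot with $L_\tau\gamma_\tau(A)\ge\delta_h$.
\begin{itemize}
\item If $j_x\notin A$, take home slot $h$, which exists because $h\in S_x$. The job $j_x$ is in $F_\tau\setminus A$, and position $2h-1$ is in $(A\cap J_\tau)\setminus F_\tau$. The slot has length $\delta_h$.
\item If $j_x\in A$, take the escape slot. Position $2h\le2s_x$ is in $F_\tau\setminus A$. Since $x\in X$, the job $j_x$ is in $(A\cap J_\tau)\setminus F_\tau$. The slot has length $M>\delta_h$.
\end{itemize}
Summing over the split elements gives $\sum_\tau L_\tau\gamma_\tau(A)\ge\Delta(A)$, so $\Phi_X(A)\ge0$.

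\medskip
\noindent\textbf{Uncovered Elements Give Violated Cuts:} Suppose that $X$ does not cover the element $(h,I)$. Let $X'=\{x\in X:s_x\ge h\}$. Let $A$ consist of
\begin{itemize}
\item all row jobs of position at most $2h-2$,
\item the upper job of $(h,I)$, and
\item the column jobs $j_x$ with $x\notin X'$.
\end{itemize}
If $s_x=H$ for all $x$, then $X'=X$, which gives the additional claim. We have $\Delta(A)=\delta_h$. In block $x$ the row jobs of $A$ are the positions $1,\dots,n_x$, where $n_x=2h-1$ for $x\in I$ and $n_x=2h-2$ otherwise. Consider each type of slot in block $x$.

In a sorting slot, $A\cap J_\tau$ and $F_\tau$ are both initial segments of the positions. One contains the other, so $\gamma_\tau(A)=0$.

The same is true in the escape slot, unless $j_x\in A\cap J_\tau$. In that case $x\in X\setminus X'$, so $2s_x\le2h-2$. Then $F_\tau\subseteq A$, and again $\gamma_\tau(A)=0$.

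Now consider home slot $h'$, where $h'\in S_x$. If $x\notin X'$, then each of $A\cap J_\tau$ and $F_\tau$ consists of $j_x$ and an initial segment, so $\gamma_\tau(A)=0$. Let $x\in X'$. If $n_x\le2h'-2$, then $A\cap J_\tau\subseteq F_\tau$ and $\gamma_\tau(A)=0$. If $n_x\ge2h'-1$, then $F_\tau\setminus A=\{j_x\}$ and $\gamma_\tau(A)=1$. The inequality $n_x\ge2h'-1$ holds only if $h'<h$, or if $h'=h$ and $x\in I$. The latter is impossible, because $x$ would then cover $(h,I)$.

Altogether,
\[
\Phi_X(A)=\sum_{x\in X'}\ \sum_{h'\in S_x,\ h'<h}\delta_{h'}\ -\ \delta_h .
\]
Fix $x\in X'$. By the rank condition~\eqref{eq:rank}, the rows of $S_x$ have distinct ranks. Since $h\le s_x$, those before $h$ have rank less than $\rho_h$. So the inner sum is at most $\sum_{i=0}^{\rho_h-1}(K+1)^i=(\delta_h-1)/K$. As $|X'|\le K$, it follows that $\Phi_X(A)\le-1$. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:cost}: Enforcing Deadlines with Flow Time}\label{sec:flowcost}

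\noindent\textbf{The Upper Bound:} First the lengths of the windows are bounded. A short window contains no gap, so its length is at most $\Gamma_0$. A long window contains only one gap, of level $1$, so its length is at most $\Gamma_0+\Gamma_1$. The partition $\cQ_\ell$ refines $\cQ_{\ell'}$ for $\ell'\ge\ell$. Hence a window of level $i\ge3$ contains only gaps of level less than $i$, and its length is at most
\[
\Gamma_0+K(\Gamma_1+\dots+\Gamma_{i-1})\le2K\,\Gamma_{i-1}.
\]

Let $X$ be a minimum cover. By Lemma~\ref{lem:feasible} and Theorem~\ref{thm:flow}, the row and column jobs can be processed within their windows, using $c_\tau$ machines in each original slot $\tau$ and none in the gaps. Only the jobs $j_x$ with $x\in X$ use their long windows. Run every stream job as soon as it is released, on the remaining $m-c_\tau$ machines.

There are at most $mT/\eps$ stream jobs, each with flow time $\eps$, so they cost at most $1$ in total. There are at most $2HK$ row jobs. One of level $i$ costs at most $(K/\Gamma_i)\cdot2K\Gamma_{i-1}=2K^2/Q$, so they cost at most $4/5$ in total. The column jobs cost at most $|X|+K\Gamma_0/\Gamma_1\le|X|+1/5$. Thus $\flow\le\cov+2$.

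\medskip
\noindent\textbf{The Lower Bound:} Fix any schedule. If its cost is at least $K$, then it is at least $\cov$. So assume that the cost is less than $K$.

A row job of level $i$ completes by the end of the level-$i$ gap that follows its window, since otherwise it costs more than $K$. A column job completes by the end of the level-$2$ gap that follows its long window, since otherwise it costs more than $\Gamma_2/\Gamma_1=Q\ge K$. Let $X$ be the set of columns $x$ for which $j_x$ completes after the end of the level-$1$ gap that follows its short window. Each of these jobs costs more than $1$. So the schedule costs at least $|X|$, and it remains to show that $X$ is a cover.

Give $j_x$ its long window if $x\in X$ and its short window otherwise. Only gaps lie between the end of a window and the end of its own gap. Hence every row or column job is processed only during gaps and during the original slots of its window.

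Next, the streams are shown to keep their machines almost fully occupied. Let $\eta=1/(2S)$ and let $t$ be the end of a slot $\tau$. Suppose that the stream jobs released before $t$ have more than $\eta$ units of work remaining at time $t$. At time $t+\eta/(2m)$ they still have more than $\eta/2$ units remaining. So more than $\eta/(2\eps)$ of them have flow time at least $\eta/(2m)$. These jobs cost at least
\[
\frac1{mT}\cdot\frac{\eta}{2\eps}\cdot\frac{\eta}{2m}=\frac{1}{16S^2m^2T\eps}=K,
\]
a contradiction. The stream jobs released during $\tau$ therefore receive at least $(m-c_\tau)L_\tau-\eta$ units of processing within $\tau$. This leaves at most $c_\tau L_\tau+\eta$ units for the row and column jobs.

Let $A$ be any set of row and column jobs. It receives at most $\eta$ units of processing in a gap. In an original slot $\tau$, only the jobs of $A\cap J_\tau$ are processed, each on at most one machine at a time. So $A$ receives at most $L_\tau\min\{c_\tau,|A\cap J_\tau|\}+\eta$ units there. Summing over all $S$ slots gives $\Phi_X(A)\ge-S\eta=-1/2$. By the second part of Lemma~\ref{lem:feasible}, $X$ is a cover. \hfill$\Box$

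\section{Conclusion}

This paper showed that preemption and migration do not suffice for a constant approximation of weighted flow time on identical machines. It also showed that the constant approximation for the GSP with a common release date extends neither to release dates, nor to related machines, nor to restricted assignment.

No matching upper bound is proved here, and the main question is whether $\log\log n$ is the right order for weighted flow time. The double logarithm arises because a gap of $k$ is obtained from $2^{O(k)}$ ranks, while the instance is exponential in the number of ranks. A much larger lower bound appears to need a different use of the cuts. The reduction also relies on a growing number of machines and on a number of distinct weights that grows with the gap. It gives no lower bound for unit weights or for a fixed number of machines. Finally, Theorem~\ref{thm:related} uses exponentially large speeds, and it would be interesting to know what is possible on related machines when all numbers are polynomially bounded.

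\appendix

\section{Hardness of Weighted Throughput Minimization}\label{sec:throughput}

With step costs, a machine can be blocked for a whole slot by a single job. No streams are needed, so the number of ranks may be large.

\begin{proofof}{Theorem~\ref{thm:throughput}}
View a set cover instance as a ranked cover instance with $s_x=H$ for all $x$, as described after Definition~\ref{def:ranked}. Build the deadline instance of Section~\ref{sec:reduction} and use $m=2H$ machines that are always available. For each slot $\tau$, add $m-c_\tau$ \emph{filler jobs} with window $\tau$ and processing time $L_\tau$. The release date and due date of each job are the endpoints of its window, where column jobs use their short windows. Column jobs have weight $1$ and all other jobs have weight $K$. There are $n=O(KH^2)$ jobs, and all numbers have $O(H\log(2HK))$ bits.

If $X$ is a cover, then Lemma~\ref{lem:feasible} and Theorem~\ref{thm:flow} give a schedule in which only jobs $j_x$ with $x\in X$ are late. It costs at most $|X|$.

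Conversely, every schedule yields a cover whose size is at most its cost. If the cost is at least $K$, take all the sets. Otherwise all row and filler jobs are on time, so the fillers occupy $m-c_\tau$ machines throughout each slot $\tau$. Let $X$ be the set of columns whose jobs are late. The cost is $|X|$. If $X$ were not a cover, Lemma~\ref{lem:feasible} would give a set $A$ of jobs, none of them late, with $\Phi_X(A)<0$. This is impossible, because the jobs of $A$ are processed within their windows using at most $c_\tau$ machines in each slot.

So the reduction preserves approximation ratios. Since $\log n=O(\log(H+K))$, the theorem follows from Theorem~\ref{thm:setcover}.
\end{proofof}

\section{Hardness on Related Machines and under Restricted Assignment}\label{sec:related}

On related machines, machine $i$ processes work at speed $\mu_i$. Suppose there are $n$ jobs, all released at time $0$, and $n$ machines with $\mu_1\ge\dots\ge\mu_n$. Given deadlines $d_j$, let $n_A(t)=|\{j\in A:d_j>t\}|$. The deadlines can be met by a preemptive migratory schedule if and only if
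\begin{equation}\label{eq:related}
p(A)\le f(A):=\int_0^\infty\big(\mu_1+\dots+\mu_{n_A(t)}\big)\,dt\qquad\text{for every set of jobs }A.
\end{equation}
This is the cut condition for the flow network of Federgruen and Groenevelt \cite{FG86}. Postponing a job helps $A$ at the rate $\mu_{n_A(t)+1}$. The idea is to give each set of a set cover instance its own range of machines, and to write the set into their speeds.

\begin{proofof}{Theorem~\ref{thm:related}}
Take a set cover instance with elements $[H]$ and sets $S_1,\dots,S_K$.

\emph{Related machines.} Let $B=K+1$, $n=K(H+1)+H$ and $o_x=(x-1)(H+1)$. There are $n$ machines, with speeds
\[
\mu_i=B^{2(n-i)+b_i},\qquad
b_i=\begin{cases}1&\text{if }i=o_x+h+1\text{ for some }x\in[K]\text{ and }h\in S_x,\\0&\text{otherwise.}\end{cases}
\]
The indices $o_x+h+1$ are distinct for distinct pairs $(x,h)\in[K]\times[H]$. The speeds are strictly decreasing integers.

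Time begins with an interval $[0,M)$, where $M$ is chosen below. This is followed by slots $\tau_K,\tau_{K-1},\dots,\tau_1$, in this order, and $\tau_x$ has length $B^{2o_x}$. For each $x$ there is one \emph{set job} and $H$ \emph{helper jobs}, all with deadline at the start of $\tau_x$. There are also $H$ \emph{element jobs}, with deadline at the end of $\tau_1$. Number the jobs $1,\dots,n$ with the element jobs last.

For $X\subseteq[K]$, let $f_X$ be the function in~\eqref{eq:related} when the deadline of set job $x$ is moved to the end of $\tau_x$ for every $x\in X$. Clearly $f_X\ge f_\emptyset$. Let $A_h=[n-H+h]$ for $h\in[H]$. Under the original deadlines, exactly $o_x+h$ jobs of $A_h$ are alive during $\tau_x$. Moving the deadline of set job $x$ raises this count by one and affects no other slot. Hence
\[
f_X(A_h)-f_\emptyset(A_h)=\sum_{x\in X}B^{2o_x}\mu_{o_x+h+1}=\sum_{x\in X}B^{2(n-h-1)+b_{o_x+h+1}}.
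\]
Let $\delta_h=B^{2(n-h-1)+1}$. The term for $x$ equals $\delta_h$ if $h\in S_x$ and $\delta_h/B$ otherwise. Since $B>K$,
\begin{equation}\label{eq:gain}
f_X(A_h)-f_\emptyset(A_h)\ge\delta_h\quad\Longleftrightarrow\quad h\in S_x\text{ for some }x\in X.
\end{equation}

It remains to choose the processing times so that only the sets $A_h$ matter. Write $f_\emptyset(A)=M(\mu_1+\dots+\mu_{|A|})+f'(A)$, where $f'(A)\ge0$ does not depend on $M$. Let $\xi_i=0$ for $0\le i\le n-H$, and $\xi_{n-H+h}=\delta_h$ for $h\in[H]$. Define
\[
y_i=f'([i])+\xi_i-f'([i-1])-\xi_{i-1},\qquad M=1+\sum_{i=1}^n|y_i|,\qquad p_i=M\mu_i+y_i .
\]
The $p_i$ are positive integers with polynomially many bits, and $p([i])=f_\emptyset([i])+\xi_i$ for all $i$. If $A$ is not an initial segment of $[n]$, then $\sum_{i\in A}\mu_i\le\mu_1+\dots+\mu_{|A|}-1$, and so $p(A)<f_\emptyset(A)$. Thus only the sets $A_h$ can violate~\eqref{eq:related}. By~\eqref{eq:gain}, the deadlines given by $X$ are feasible if and only if $X$ is a set cover.

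Each job costs $0$ if it meets its original deadline. Set job $x$ costs $1$ if it misses this deadline but completes by the end of $\tau_x$. In every other case a job costs $K$. A cover $X$ gives a schedule of cost at most $|X|$. In a schedule of cost less than $K$, the set jobs that cost $1$ form a cover. So the reduction preserves approximation ratios, and Theorem~\ref{thm:setcover} applies.

\emph{Restricted assignment.} Use one machine for each set. Machine $x$ has a private job of processing time $H$, which costs $1$ if it completes after time $H$. Element $h$ is a job of processing time $1$ that may use the machines $x$ with $h\in S_x$, and it costs $K$ if it completes after time $H$. All other costs are $0$. Given a cover, run the element jobs first on its machines. This costs at most the size of the cover. In a schedule of cost less than $K$, the element jobs complete by time $H$, and every machine that works on them has a late private job. These machines form a cover. Theorem~\ref{thm:setcover} applies again.
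\end{proofof}

\section{Omitted Proofs}\label{sec:omitted}

\begin{proofof}{Theorem~\ref{thm:flow}}
In slot $\tau$, the jobs of $A$ can use at most $\min\{c_\tau,|A\cap J_\tau|\}$ machines at a time. So the condition is necessary.

For sufficiency, let $J$ be the set of all jobs. Build a network with an arc of capacity $p_j$ from the source to each job $j$, an arc of capacity $L_\tau$ from each $j\in J_\tau$ to $\tau$, and an arc of capacity $c_\tau L_\tau$ from each slot $\tau$ to the sink. Consider a cut, and let $A$ be the set of jobs on its source side. Each slot contributes either $c_\tau L_\tau$ or $|A\cap J_\tau|L_\tau$ to the cut. So the cut has value at least $p(J\setminus A)+p(A)+\Phi(A)\ge p(J)$. Hence there is an integral flow that saturates all source arcs.

This flow assigns to slot $\tau$ at most $L_\tau$ units of each job and at most $c_\tau L_\tau$ units in total. McNaughton's rule \cite{McN59} schedules them: lay the amounts end to end and cut the result into pieces of length $L_\tau$, one for each machine. No job overlaps itself, since its amount is at most $L_\tau$.
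\end{proofof}

\begin{proofof}{Lemma~\ref{lem:gadget}}
Fix a sparse set $Y$, and let $y_\sigma\le D/2$ be the number of its pairs that contain $\sigma$. By concavity, $1-t\ge4^{-t}$ for $t\in[0,1/2]$. So a uniformly random function $\varphi:\Sigma\to[D]$ satisfies $(\sigma,\varphi(\sigma))\notin Y$ for all $\sigma$ with probability
\[
\prod_{\sigma\in\Sigma}\Big(1-\frac{y_\sigma}{D}\Big)\ge4^{-|Y|/D}\ge4^{-k}.
\]
The probability that $q$ independent functions all fail for $Y$ is at most $\exp(-q4^{-k})=\exp(-35^k)$. There are at most $2^{|\Sigma|D}\le2^{35^k}$ sparse sets. By the union bound, suitable functions exist. There are $D^{q|\Sigma|}=2^{2^{O(k)}}$ candidates, and each can be tested against all sparse sets in time $2^{2^{O(k)}}$. So exhaustive search finds them.
\end{proofof}

\begin{proofof}{Proposition~\ref{prop:size}}
Let $N=2HK$. There are at most $HK$ elements and $K+1\le N$, so $M\le N^R$. A block has at most $3H+1$ slots, each of length at most $M$. Therefore $\Gamma_0\le N^{R+2}$ and $S\le K(3H+k+3)$. Also $Q\le N^3$ and $T\le2K\Gamma_{k+2}$. It follows that $T$ and $1/\eps$ are $N^{O(R+k)}$. The instance has at most $2HK+K+mT/\eps=N^{O(R+k)}$ jobs, and it can be written down within a time bound of the same form. The row jobs have at most $k$ distinct weights, and the column and stream jobs have one weight each.

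Multiply all times by $1/\eps$ and all weights by $mT\Gamma_{k+2}$. This makes all of the data integral and multiplies the cost of every schedule by the same factor. A single gap of level $k+2$ contains $m\Gamma_{k+2}/\eps$ stream jobs. Since $m\ge2$ and $1/\eps\ge K$,
\[
n\ \ge\ m\Gamma_{k+2}/\eps\ \ge\ mK\,\Gamma_{k+2}.
\]
Before scaling, all release dates and processing times are at most $T$. After scaling they are at most $2K\Gamma_{k+2}/\eps\le Kn\le n^2$. The scaled weights are at most $KmT\Gamma_{k+2}\le2mK^2\Gamma_{k+2}^2\le n^2$.
\end{proofof}

\end{document}
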